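\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{remark}[theo]{Remark}
\numberwithin{equation}{section}

\def\e{\varepsilon}
\def\G{\Gamma}
\def\g{\gamma}
\def\D{\Delta}
\def\pp{\partial}
\def\reg{\lambda_\Gamma}
\def\bG{\overline G}
\def\Vol{\mathrm{Vol}}
\def\C{\mathbb C}
\def\la{\langle}
\def\ra{\rangle}

\begin{document}

\title[Energy rigidity for hyperbolic groups]{Energy rigidity of harmonic maps into spheres\\ for hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a normal cover of a closed Riemannian manifold, with non-elementary hyperbolic deck group. Consider all maps from $X$ to Hilbert spheres that are equivariant under some representation weakly contained in the regular representation. We prove that, up to isometry, exactly one of them has least energy. It is smooth and takes its values in a boundary representation.

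We deduce that, along a strongly convergent sequence of unitary representations, the equivariant energy minimizers are eventually smooth, in every dimension, and converge to this map. For universal covers of surfaces these are results of Song and of Caniato, Li and Song.

The proof rests on the uniqueness of the tempered ground state of a periodic Schr\"odinger operator, which we derive from an Ancona inequality at the bottom of the spectrum.
\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a closed connected smooth Riemannian manifold of dimension $m\geq 2$, and let $X\to M$ be a connected normal Riemannian cover whose deck group $\G$ is non-elementary word hyperbolic. The main example is the universal cover of a negatively curved manifold, but we make no assumption on the curvature. We write $d$ for the distance on $X$, $\pp X$ for its Gromov boundary and $\D=-\mathrm{div}\,\nabla$ for the Laplacian.

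Let $\pi$ be a unitary representation of $\G$ on a separable complex Hilbert space $H$. A map $u:X\to H$ is \emph{equivariant} if $u(\g x)=\pi(\g)u(x)$, and it is a \emph{unit map} if $|u|=1$. We denote by $L^2_\pi$ and $H^1_\pi$ the spaces of equivariant maps that are locally $L^2$ and locally $H^1$, with norms computed on $M$. Set
\[ E(u):=\int_M|du|^2,\qquad E(\pi):=\inf\{E(u): u\in H^1_\pi,\ |u|=1\}. \]
The shape of $u$ is recorded by its \emph{Gram kernel} $K_u(x,y):=\la u(x),u(y)\ra$, which determines the induced tensor $g_u:=\mathrm{Re}\la du,du\ra$ on $M$. Two equivariant maps are \emph{congruent} if they have the same Gram kernel. This means that they differ by an equivariant isometry between the closed spans of their images.

Let $\reg$ be the regular representation. We call $\pi$, and the maps equivariant under $\pi$, \emph{tempered} if $\|\pi(a)\|\leq\|\reg(a)\|$ for all $a\in\C\G$. For instance, the Koopman representation on $L^2(\pp X,\nu)$ is tempered for every quasi-invariant measure $\nu$ (\cite{Ad}, \cite{Ku}). Our main result is the following.

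\begin{theo}[Energy rigidity]\label{main}
There exist an ergodic quasi-invariant measure $\nu$ on $\pp X$ and a smooth equivariant harmonic unit map $u_0:X\to L^2(\pp X,\nu)$, whose values are positive functions, such that every tempered unit map $u$ of class $H^1$ satisfies
\[ E(u)\;\geq\;E_0:=E(u_0), \]
with equality if and only if $u$ is congruent to $u_0$. The representation on the closed span of $u_0(X)$ is irreducible. Moreover $E(\reg)=E_0$, and this infimum is not attained in $\reg$.
\end{theo}

When $X$ is a rank one symmetric space of volume entropy $h$, the map $u_0$ is the square root of the Poisson kernel, and $g_{u_0}=\frac{h^2}{4m}\,g$ (see Remark~\ref{symmetric}). In general there is no formula for $u_0$, and its energy density is one of the unknowns.

A sequence $\pi_j$ \emph{converges strongly} if $\|\pi_j(a)\|\to\|\reg(a)\|$ for all $a\in\C\G$. The map $u_0$ is the universal limit along such sequences.

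\begin{theo}\label{convergence}
Assume that $\pi_j$ converges strongly.
\begin{itemize}
\item[1)] We have $E(\pi_j)\to E_0$. If $u_j\in H^1_{\pi_j}$ are unit maps with $E(u_j)\to E_0$, then $K_{u_j}\to K_{u_0}$ in $L^2_{loc}(X\times X)$ and $g_{u_j}\to g_{u_0}$ in $L^1(M)$.
\item[2)] If $u_j\in H^1_{\pi_j}$ are unit maps with $E(u_j)=E(\pi_j)$, then $u_j$ is smooth for $j$ large, $K_{u_j}\to K_{u_0}$ in $C^\infty_{loc}(X\times X)$ and $g_{u_j}\to g_{u_0}$ in $C^\infty(M)$.
\end{itemize}
\end{theo}

Minimizers exist whenever $\pi_j$ is finite dimensional. Their smoothness is part of the conclusion, since minimizing maps into spheres can be singular when $m\geq3$. Strongly convergent finite dimensional representations exist for surface groups \cite{LM}, and for virtually special groups, which include the fundamental groups of closed hyperbolic $3$-manifolds \cite{MT}. For a free group, independent Haar unitaries converge strongly almost surely \cite{CM}. Hence:

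\begin{cor}\label{random}
Assume that $\G$ is free, and let $\pi_N:\G\to U(N)$ send a basis to independent Haar distributed matrices. Fix $k$ and $\e>0$. With probability tending to $1$ as $N\to\infty$, every minimizer $u$ for $\pi_N$ is smooth and satisfies $\|g_u-g_{u_0}\|_{C^k(M)}<\e$.
\end{cor}

This kind of rigidity was discovered by Song \cite{So} for the universal cover of a Riemann surface of negative Euler characteristic, closed or punctured. He proved that the induced metrics converge to one eighth of the hyperbolic metric. Caniato, Li and Song \cite{CLS} then showed that the limit map itself is unique. Both papers rely on the conformal invariance of the energy, which reduces the problem to the hyperbolic plane, and on identities for the Poisson kernel of the disc. These tools are not available for a general metric in dimension $m\geq3$, nor for other covers of a surface. To our knowledge, Theorems~\ref{main} and~\ref{convergence} are the first results of this type in which there is no homogeneous model. We treat closed manifolds only, and we do not address the area and volume functionals, which are also discussed in \cite{CLS}.

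Both theorems come from a linear statement, which has other consequences. Let $V$ be a smooth real function on $M$, normalized by adding a constant so that the spectrum of $L:=\D-V$ on $L^2(X)$ has bottom $0$. A \emph{ground state} of $L$ is a nonzero tempered map $\Phi\in L^2_\pi$ such that $L\Phi=0$.

\begin{theo}[Uniqueness of the ground state]\label{ground}
The operator $L$ has a ground state $\Psi$ with $\|\Psi\|^2=\Vol(M)$, and every ground state is congruent to a scalar multiple of $\Psi$. If $\pi_j$ are finite dimensional and converge strongly, and if $\Phi_j\in L^2_{\pi_j}$ is an eigenvector of $L$ for the lowest eigenvalue with $\|\Phi_j\|^2=\Vol(M)$, then $K_{\Phi_j}\to K_\Psi$ in $C^\infty_{loc}(X\times X)$.
\end{theo}

Song asks in the introduction of \cite{So} for the limit shape of the first eigensections along a strongly convergent sequence, and for the limit shape of the metrics that maximize the first eigenvalue. For closed manifolds, Theorem~\ref{ground} answers the first question. The next corollary answers the second one within a conformal class of a closed surface. Call a smooth function $W\geq0$ on $M$ \emph{admissible} for $\pi$ if $\D-W\geq0$ on $H^1_\pi$, and let $\Lambda(\pi)$ be the supremum of $\int_MW$ over admissible $W$. When $m=2$, $\Lambda(\pi)$ is the supremum, over the conformal class, of the area times the lowest eigenvalue on $L^2_\pi$.

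\begin{cor}\label{maximizers}
If $\pi_j$ converges strongly, then $\Lambda(\pi_j)\to E_0$. If $W_j$ is admissible for $\pi_j$ and $\int_MW_j\to E_0$, then $W_j\to|du_0|^2$ weakly as measures.
\end{cor}

Finally, let $X$ be the universal cover of a negatively curved manifold, and let $\lambda_0$ be the bottom of the spectrum of $\D$ on $L^2(X)$. Consider the equivariant families $(\nu_x)_{x\in X}$ of equivalent finite measures on $\pp X$ for which $\Phi(x):=(d\nu_x/d\nu_o)^{1/2}\in L^2(\nu_o)$ is continuous and locally $H^1$, where $o$ is a base point. Mohsen \cite{Mo} showed that the infimum of the Rayleigh quotient $E(\Phi)/\|\Phi\|^2$ is $\lambda_0$, and that the minimizer is unique in constant curvature. Ledrappier and Lim \cite{LL} showed that in variable curvature the infimum is attained, by a family whose cocycle is the square of the $\lambda_0$-Martin kernel.

\begin{cor}\label{mohsen}
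Up to a constant factor, this family is the only minimizer.
\end{cor}

The sections follow the order of the argument. In Section~\ref{sec:potential} we construct positive ground states, and we use them to prove a Hardy inequality for $L$. In Section~\ref{sec:ancona} we deduce an Ancona inequality at the bottom of the spectrum. Such inequalities go back to Ancona \cite{An} for coercive operators. At the bottom of the spectrum they are due to Gou\"ezel and Lalley \cite{GL} and Gou\"ezel \cite{Go} for random walks, and to Ledrappier and Lim \cite{LL} for the Laplacian in negative curvature. We need one for Schr\"odinger operators on an arbitrary hyperbolic cover. We keep the induction on scales of these papers, and replace their barrier estimates by an Agmon estimate \cite{Ag}.

In Section~\ref{sec:ground} we show that the boundary measures of all positive ground states dominate one fixed measure, and Theorem~\ref{ground} follows. In Section~\ref{sec:proof} we show that a minimizing unit map $u_0$ is smooth and is a ground state of $\D-|du_0|^2$, and we prove Theorems~\ref{main} and~\ref{convergence}. The Appendix contains an $\e$-regularity theorem whose constants do not depend on the dimension of the sphere.

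\begin{remark}
We fix a point $o\in X$ and a bounded open fundamental domain $D$ with null boundary, and we set $|\g|:=d(o,\g o)$. The letters $C,c$ denote positive constants that may change from line to line. Unless otherwise stated, they depend only on $X$, $\G$ and $V$.
\end{remark}

\section{Tempered maps and potential theory}\label{sec:potential}

\subsection{Tempered maps}
For a smooth real function $V$ on $M$, the operator $L=\D-V$ is self-adjoint on $L^2_\pi$, with quadratic form
\[ Q(u):=\int_M|du|^2-V|u|^2,\qquad u\in H^1_\pi. \]
Let $b(\pi)$ be the bottom of its spectrum. We identify $L^2(X)$ with $L^2_{\reg}$ by sending $f$ to $x\mapsto(f(\g^{-1}x))_{\g\in\G}$. The $L^2$ elliptic estimates hold for maps with values in $H$, with constants independent of $H$, as one sees by summing over coordinates.

We say that a sequence $\pi_j$ is \emph{asymptotically tempered} if $\limsup\|\pi_j(a)\|\leq\|\reg(a)\|$ for all $a\in\C\G$. The next lemma is standard; compare \cite{HM}.

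\begin{lem}\label{bottom}
If $\pi_j$ is asymptotically tempered, then $\liminf b(\pi_j)\geq b(\reg)$. In particular $b(\pi)\geq b(\reg)$ for tempered $\pi$. If $\pi_j$ converges strongly, then $b(\pi_j)\to b(\reg)$.
\end{lem}

\begin{proof}
Let $p(x,y)$ be the kernel of $e^{-L}$ on $X$. On $L^2_\pi=L^2(D)\otimes H$ we have $e^{-L}=\sum_\g A_\g\otimes\pi(\g)$, where $A_\g$ has kernel $p(x,\g y)$. The operators $A_\g$ are compact, and $\sum\|A_\g\|<\infty$ by the Gaussian upper bound. So $e^{-L}$ is approximated in norm, uniformly in $\pi$, by matrices over $\C\G$. The sequence $\pi_j$ defines a $*$-homomorphism from $C^*_r(\G)$ to $\prod B(H_j)/\bigoplus B(H_j)$. It is completely contractive. In the case of strong convergence it is injective, hence completely isometric, and the same is true for every subsequence. It remains to note that the norm of $e^{-L}$ on $L^2_\pi$ is $e^{-b(\pi)}$.
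\end{proof}

\begin{lem}\label{compact}
Let $\pi_j$ be asymptotically tempered, let $u_j\in H^1_{\pi_j}$ be bounded in $H^1$, and let $\omega$ be a nonprincipal ultrafilter. There is a tempered map $u$ of class $H^1$ such that, along $\omega$,
\[ K_{u_j}\to K_u \text{ as distributions},\qquad \int_Mf|u_j|^2\to\int_Mf|u|^2\quad\text{for all } f\in L^\infty(M), \]
and $E(u)\leq\lim_\omega E(u_j)$.
\end{lem}

\begin{proof}
The ultraproduct of the $\pi_j$ is tempered. For $\varphi\in L^2(X)$ with compact support, let $T\varphi$ be the class of the sequence $T_j\varphi:=\int\varphi u_j$. We restrict the ultraproduct to the closed span of these vectors, which is invariant and separable.

Let $\Omega$ be a smooth bounded domain, and let $(e_i)$ be a real orthonormal basis of Neumann eigenfunctions of $\Omega$, with eigenvalues $\mu_i\to\infty$. The sums
\[ \sum_i(1+\mu_i)|T_je_i|^2=\|u_j\|^2_{H^1(\Omega)} \]
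are bounded. Hence $u:=\sum e_i\,Te_i$ belongs to $H^1(\Omega)$, and $T\varphi=\int\varphi u$ for $\varphi$ supported in $\Omega$. These maps patch together into an equivariant map on $X$, and the Gram kernels converge. The tails $\sum_{i>N}|T_je_i|^2$ are small uniformly in $j$, which gives the second limit. Finally, choose an orthonormal basis $(Y_i)$ of the $L^2$ vector fields on $D$ that consists of smooth fields with compact support in $D$. Then $E(u)=\sum_i|T(\mathrm{div}\,Y_i)|^2\leq\lim_\omega E(u_j)$.
\end{proof}

For a finite quasi-invariant measure $\nu$ on $\pp X$, the Koopman representation is
\[ \kappa_\nu(\g)f=(d\g_*\nu/d\nu)^{1/2}\,f\circ\g^{-1}. \]
The action of $\G$ on $\pp X$ is topologically amenable, so $\kappa_\nu$ extends to $C(\pp X)\rtimes_r\G$ and is tempered (\cite{Ad}, \cite[Chapters 4 and 5]{BO}). Conversely, every tempered representation is dominated by a Koopman representation. The passage to the crossed product in the next proof is also used in \cite{CLS}.

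\begin{lem}\label{modulus}
Let $\pi$ be tempered. There are a quasi-invariant measure $\nu$ on $\pp X$ and an equivariant map $v\mapsto[v]$, from $H$ to the nonnegative functions in $L^2(\pp X,\nu)$, which preserves the norm and satisfies $|\la v,w\ra|\leq\la[v],[w]\ra$. If $u\in H^1_\pi$, then $[u]\in H^1_{\kappa_\nu}$ and $|d[u]|\leq|du|$ almost everywhere.
\end{lem}

\begin{proof}
Since $C^*_r(\G)\subset C(\pp X)\rtimes_r\G$, the space $H$ embeds equivariantly in a separable representation of the crossed product \cite[2.10.2]{Di}. Let $P$ be the projection valued measure on $\pp X$ of that representation, and let $\nu$ be a finite measure with the same null sets. By covariance, $\nu$ is quasi-invariant. Let $[v]^2$ be the density of $\la P(\cdot)v,v\ra$ with respect to $\nu$. The map $v\mapsto[v]$ is equivariant and preserves the norm. By the Cauchy--Schwarz inequality, the density of $\la P(\cdot)v,w\ra$ has modulus at most $[v][w]$. This gives the stated inequality, which implies that $v\mapsto[v]$ is $1$-Lipschitz. The last assertion follows by taking difference quotients.
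\end{proof}

From now until the end of Section~\ref{sec:ground}, we assume that $b(\reg)=0$. Then $Q\geq0$ on tempered maps, and the ground states are the nonzero tempered maps with $Q=0$. They are smooth. A ground state $\Psi$ is \emph{positive} if its representation is some $\kappa_\nu$ and $\Psi(x)\geq0$ for all $x$. A \emph{solution} is a real function $\varphi$ on $X$ with $L\varphi=0$.

\begin{lem}\label{perron}
Ground states exist. If $\Phi$ is a ground state, then $[\Phi]$ is a positive ground state and $K_\Phi=K_{[\Phi]}>0$ everywhere. If the representation of $\Phi$ is $\kappa_\nu$, the same holds with $[\Phi](x)$ replaced by the function $\xi\mapsto|\Phi(x)(\xi)|$.
\end{lem}

\begin{proof}
For existence, apply Lemma~\ref{compact} to functions $f_j\in H^1(X)$ with $\|f_j\|=1$ and $Q(f_j)\to0$.

If $\Phi$ is a ground state, then $Q([\Phi])\leq Q(\Phi)=0$, so $[\Phi]$ is a ground state. For fixed $y$, the function $K_{[\Phi]}(\cdot,y)-\mathrm{Re}\,K_\Phi(\cdot,y)$ is a nonnegative solution that vanishes at $y$. By the Harnack inequality it vanishes identically. As $|K_\Phi|\leq K_{[\Phi]}$, we get $K_\Phi=K_{[\Phi]}\geq0$. Choose $x$ with $\Phi(x)\neq0$. The nonnegative solution $K_\Phi(\cdot,x)$ is positive at $x$, hence everywhere. So $\Phi$ never vanishes, and the argument applies to every $x$. The pointwise modulus on $L^2(\nu)$ has all the properties of $[\,\cdot\,]$ that we used.
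\end{proof}

\subsection{Green function}
For $0<\e\leq1$, let $G_\e(x,y)$ be the kernel of $(L+\e)^{-1}$ on $L^2(X)$. It is positive and symmetric, and it increases to a limit $G=G_0$ as $\e\to0$. We recall the basic alternative of criticality theory (\cite[Chapter 4]{Pi}, \cite{Gr}). Either $G$ is finite off the diagonal, and is then the minimal Green function of $L$, or all positive solutions are proportional.

The second case is impossible. Indeed, the Gram kernel of a ground state $\Phi$ would have rank one, so $\G$ would act on the span of $\Phi(X)$ by a character. This character would be trivial, because $K_\Phi(\g o,o)>0$. But the trivial representation of a nonamenable group is not tempered.

Thus $G$ is finite off the diagonal and locally integrable. It is convenient to remove the pole. Set $\bG_\e(x,y):=G_\e(x,y)$ if $d(x,y)\geq1$ and $\bG_\e(x,y):=1$ otherwise, and write $\bG:=\bG_0$ and $\bG(\g):=\bG(o,\g o)$.

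\begin{lem}\label{harnack}
For all $\e\in[0,1]$ and all $x,x',y,y'\in X$,
\begin{equation}\label{H1}
\bG_\e(x,y)\leq e^{C(1+d(x,x')+d(y,y'))}\,\bG_\e(x',y').
\end{equation}
Every nonnegative solution $\varphi$ satisfies
\begin{equation}\label{H2}
\bG(x,y)\,\varphi(y)\leq C\varphi(x).
\end{equation}
\end{lem}

\begin{proof}
By cocompactness and the inequalities $G_1\leq G_\e\leq G$, the function $\bG_\e$ lies between two positive constants on $\{d(x,y)\leq3\}$. On $\{d(x,y)\geq2\}$ the Harnack inequality applies in each variable. Moving the points in steps of length $1/4$ gives \eqref{H1}. If $d(x,y)\leq1$, then \eqref{H2} is the Harnack inequality. It extends outside the ball $B(y,1)$ by the maximum principle, applied to the Dirichlet Green functions of an exhaustion of $X$.
\end{proof}

Hyperbolic groups have the property of rapid decay (\cite{Jo}, \cite{dH}): there is $s_1>0$ such that
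\begin{equation}\label{RD}
\|\reg(a)\|^2\leq C\sum_\g|a(\g)|^2(1+|\g|)^{s_1}\qquad\text{for all }a\in\C\G.
\end{equation}

\begin{lem}\label{bounded}
Let $t\geq0$. If $\sum_\g\bG(\g)^2e^{-2t|\g|}(1+|\g|)^{s_1}<\infty$, then the kernel $e^{-td(x,y)}G(x,y)$ defines a bounded operator on $L^2(X)$.
\end{lem}

\begin{proof}
The part $d(x,y)<1$ is bounded by the Schur test. Let $x\in\g D$ and $y\in\g'D$ with $d(x,y)\geq1$. By \eqref{H1}, the kernel at $(x,y)$ is at most a constant times $F(\g^{-1}\g')$, where $F(\g)=e^{-t|\g|}\bG(\g)$. Convolution by $F$ is bounded on $\ell^2(\G)$ by \eqref{RD}.
\end{proof}

\begin{prop}[Hardy inequality]\label{hardy}
For every $a>0$ there is $c_a>0$ such that, for all $w\in X$ and $f\in H^1(X)$,
\[ Q(f)\;\geq\;c_a\int_Xe^{-ad(w,x)}|f(x)|^2\,dx. \]
\end{prop}

\begin{proof}
Let $\Phi$ be a ground state. The function $k(\g):=K_\Phi(\g o,o)$ is a matrix coefficient of a tempered representation. So \eqref{RD} gives $\sum k(\g)^2(1+|\g|)^{-s_1}<\infty$ by duality. By \eqref{H2} with $\varphi=K_\Phi(\cdot,o)$, we have $\bG(\g)\leq Ck(\g)/k(1)$. Hence Lemma~\ref{bounded} applies with $t=a/2$.

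Set $\sigma:=e^{-ad(w,\cdot)/2}$. Since $\sigma(x)\sigma(y)\leq e^{-ad(x,y)/2}$, the operator $\sigma(L+\e)^{-1}\sigma$ is bounded uniformly in $w$ and $\e$. This means that $c_a\|\sigma f\|^2\leq Q(f)+\e\|f\|^2$. Let $\e\to0$.
\end{proof}

\section{Ancona inequality at the bottom of the spectrum}\label{sec:ancona}

Let $(p|q)_w$ be the Gromov product, and let $\delta$ be such that $(p|r)_w\geq\min\{(p|q)_w,(q|r)_w\}-\delta$ for all points of $X$. Fix $a>0$ with $e^{2a\delta}\leq2$. We first construct a substitute for the angle at $w$.

\begin{lem}\label{angle}
There is a constant $C_1$ with the following property. Let $w\in X$, and let $A_0,A_1\subset X$ satisfy $d(A_0,A_1)\geq1$ and $(p|q)_w\leq2\delta$ for all $p\in A_0$, $q\in A_1$. Then there is a Lipschitz function $\theta:X\to[0,1]$, equal to $0$ on $A_0$ and to $1$ on $A_1$, such that $|\nabla\theta|\leq C_1e^{-ad(w,\cdot)}$.
\end{lem}

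\begin{proof}
Set $\rho(p,q):=e^{-a(p|q)_w}$. We recall the classical chain inequality (see \cite[Chapter 7]{GH}):
\[ \rho(p_0,p_n)\leq2\Sigma,\qquad\text{where }\Sigma:=\sum_{i=1}^n\rho(p_{i-1},p_i). \]
To prove it by induction, remove one link so that each of the two remaining chains has sum at most $\Sigma/2$, and use hyperbolicity twice.

Cut a path from $A_0$ to $A_1$ into arcs whose lengths lie in $[1,2]$. If one of them joins $p$ to $q$, then the integral of $e^{-ad(w,\cdot)}$ along it is at least $e^{-4a}\rho(p,q)$. So $A_0$ and $A_1$ are at distance at least $c:=e^{-4a-2a\delta}/2$ for the length metric $d_a$ with density $e^{-ad(w,\cdot)}$. Take $\theta:=\min\{1,d_a(\cdot,A_0)/c\}$.
\end{proof}

\begin{theo}\label{ancona}
If $y$ lies on a minimizing geodesic segment from $x$ to $z$, then
\[ \bG(x,z)\leq C\,\bG(x,y)\,\bG(y,z). \]
\end{theo}

\begin{proof}
We prove the inequality for $\bG_\e$, with a constant independent of $\e\in(0,1]$. Let $s_0$ be a large constant. Parametrize the segment by arc length as $\ell:[-S,T]\to X$, with $\ell(0)=y$. If $\min\{S,T\}<s_0$, the inequality follows from \eqref{H1}. Otherwise, for $s\in[s_0,S]$ and $t\in[s_0,T]$, consider the closed balls
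\[ B^-_s:=\overline B(\ell(-s),s/10),\qquad B^+_t:=\overline B(\ell(t),t/10), \]
and set
\[ \Theta(s,t):=\max\Big\{\frac{G_\e(p,q)}{G_\e(p,y)\,G_\e(q,y)}:\ p\in B^-_s,\ q\in B^+_t\Big\}. \]
We claim that
\begin{equation}\label{halving}
\Theta(s,t)\leq\Theta(s/2,t)+e^{-s}\qquad\text{if }s\geq\max\{t,2s_0\}.
\end{equation}
By symmetry, the same then holds with the roles of $s$ and $t$ exchanged. Starting from $(S,T)$, we halve the larger argument until both are less than $2s_0$. At that point $\Theta\leq C$ by \eqref{H1}, and the errors add up to at most $2$. So it suffices to prove \eqref{halving}.

\smallskip
{\it Step 1. A subsolution.}
Fix $p\in B^-_s$ and $q\in B^+_t$. Let $\chi$ be a cutoff function supported in $B(q,1)$, equal to $1$ on $B(q,1/2)$, with $0\leq\chi\leq1$ and $\|\chi\|_{C^2}\leq C$. Set
\[ h:=(1-\chi)\,G_\e(\cdot,q)-\Theta(s/2,t)\,G_\e(q,y)\,G_\e(\cdot,y). \]
This function is smooth except at $y$, where it tends to $-\infty$. By the definition of $\Theta(s/2,t)$, we have $h\leq0$ on the ball $B^-_{s/2}$, which has center $w:=\ell(-s/2)$ and radius $s/20$. Interior estimates for $G_\e(\cdot,q)$ give
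\[ (L+\e)h\leq C\,1_{B(q,1)}\ \text{ on }\{h>0\},\qquad h^+\leq C\ \text{ on }B(q,1). \]
Moreover $h^+\in L^2(X)$, since $h^+\leq C(L+\e)^{-1}1_{B(q,1/4)}$ by the Harnack inequality.

\smallskip
{\it Step 2. The weighted estimate.}
Let $\eta$ be a Lipschitz function with compact support. Testing against $\eta^2h^+$ gives
\[ Q(\eta h^+)\leq\int|\nabla\eta|^2(h^+)^2+C\int_{B(q,1)}\eta^2. \]
By Proposition~\ref{hardy},
\begin{equation}\label{agmon}
c_a\int e^{-ad(w,\cdot)}\eta^2(h^+)^2\leq\int|\nabla\eta|^2(h^+)^2+C\int_{B(q,1)}\eta^2.
\end{equation}
As $h^+\in L^2$, this inequality extends to all bounded Lipschitz functions $\eta$.

Let $p'\in B(p,1)$ and $q'\in B(q,1)$. The products $(p'|\ell(-s))_w$ and $(q'|\ell(t))_w$ are at least $2s/5-1>2\delta$, whereas $(\ell(-s)|\ell(t))_w=0$. Hence $(p'|q')_w\leq2\delta$. Lemma~\ref{angle} provides a function $\theta$ equal to $0$ on $B(q,1)$ and to $1$ on $B(p,1)$. Take
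\[ \eta:=e^{\tau\theta},\qquad\tau:=C_1^{-1}(c_a/2)^{1/2}\,e^{as/40}. \]
Where $h>0$ we have $d(w,\cdot)\geq s/20$, and therefore $|\nabla\eta|^2\leq\frac{c_a}2e^{-ad(w,\cdot)}\eta^2$. So the first term on the right of \eqref{agmon} is absorbed by the left hand side. On $B(p,1)$ we have $\eta=e^\tau$ and $d(w,\cdot)\leq s$. We obtain
\[ \int_{B(p,1)}(h^+)^2\leq Ce^{as-2\tau}. \]

\smallskip
{\it Step 3. Conclusion.}
On $B(p,1)$ we have $(L+\e)h=0$. The local maximum principle gives $h(p)\leq Ce^{as/2-\tau}$. Since $t\leq s$, \eqref{H1} gives $G_\e(p,y)G_\e(q,y)\geq e^{-Cs}$. Dividing, we get
\[ \frac{G_\e(p,q)}{G_\e(p,y)\,G_\e(q,y)}\leq\Theta(s/2,t)+e^{Cs-\tau}. \]
As $\tau$ grows exponentially with $s$, this proves \eqref{halving} if $s_0$ is large enough.
\end{proof}

Fix $R$ such that every point of $X$ is within distance $R$ of $\G o$, and set
\[ S_n:=\{\g\in\G:\ n-R\leq|\g|\leq n+R\},\qquad a_n:=\sum_{\g\in S_n}\bG(\g)^2. \]
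We will use Theorem~\ref{ancona} only through the following lower bound. It corresponds to the vanishing of the pressure in \cite{GL}, \cite{Go} and \cite{LL}.

\begin{prop}\label{spheres}
There is $c>0$ such that $a_n\geq c$ for all $n>R$.
\end{prop}

\begin{proof}
Let $|\g|>n>R$. Let $y$ be the point at distance $n$ from $o$ on a minimizing segment from $o$ to $\g o$, and choose $\g_1$ with $d(\g_1o,y)\leq R$. Then $\g_1\in S_n$, and $\g_2:=\g_1^{-1}\g$ satisfies $|\g_2|\leq|\g|$. By Theorem~\ref{ancona} and \eqref{H1},
\[ \bG(\g)^2\leq C_2\,\bG(\g_1)^2\,\bG(\g_2)^2, \]
with $C_2$ independent of $n$. For $t>0$, the finite sums $Z_N:=\sum_{|\g|\leq N}e^{t|\g|}\bG(\g)^2$ therefore satisfy
\[ Z_N\leq Z_n+C_2\,e^{t(n+R)}a_n\,Z_N. \]
Suppose that $C_2a_n<1$. Then $Z_N$ is bounded in $N$ for some $t>0$. By Lemma~\ref{bounded}, $G$ is bounded on $L^2(X)$. So $(L+\e)^{-1}$ is bounded uniformly in $\e$, which contradicts $b(\reg)=0$.
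\end{proof}

\section{Uniqueness of the ground state}\label{sec:ground}

\subsection{Boundary measures}
Consider the probability measures
\[ \mu_n:=\frac1{a_n}\sum_{\g\in S_n}\bG(\g)^2\,\delta_{\g o} \]
on the compact space $X\cup\pp X$, and fix a weak limit point $\mu$. It is a probability measure on $\pp X$, chosen without reference to any ground state.

To a positive ground state $\Psi$ with values in $L^2(\pp X,\nu)$ we associate the measures $\nu_x:=\Psi(x)^2\nu$. They satisfy $\g_*\nu_x=\nu_{\g x}$.

\begin{prop}\label{domination}
For every positive ground state, the measures $\nu_x$ are mutually equivalent, and $\mu$ is absolutely continuous with respect to $\nu_o$.
\end{prop}

\begin{proof}
In this proof the constants may depend on $\Psi$. Apply \eqref{H2} to the solutions $\la\Psi(\cdot),f\ra$, for all $f\geq0$ in $L^2(\nu)$. We get $\bG(x,y)\Psi(y)\leq C\Psi(x)$ almost everywhere, that is,
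\begin{equation}\label{lower}
\nu_x\geq c\,\bG(x,y)^2\,\nu_y.
\end{equation}
This proves the first assertion. In particular the support of $\nu_o$ is $\G$-invariant, so it contains two distinct points. Let $U_1,U_2$ be neighborhoods of these points with disjoint closures.

We now argue as in Sullivan's shadow lemma \cite{Su}. All geodesics from $U_1$ to $U_2$ meet a fixed ball. Since triangles are thin, there is $T$ with the following property: for every $p\in X$ there is $i\in\{1,2\}$ such that all rays from $p$ to $U_i$ meet $\overline B(o,T)$. Let $O(\g)\subset\pp X$ be the closed set of endpoints of the rays from $o$ that meet $\overline B(\g o,T)$. Taking $p=\g^{-1}o$, we find that $\nu_{\g o}(O(\g))\geq\min_i\nu_o(U_i)>0$. By \eqref{lower},
\[ \nu_o(O(\g))\geq c\,\bG(\g)^2. \]

By hyperbolicity, a point of $\pp X$ belongs to a bounded number of the sets $O(\g)$, $\g\in S_n$, uniformly in $n$. Let $f\geq0$ be continuous on $X\cup\pp X$. There are numbers $\eta_n\to0$ such that $f(\g o)\leq f(\xi)+\eta_n$ for all $\g\in S_n$ and $\xi\in O(\g)$. Using Proposition~\ref{spheres}, we get
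\[ \int f\,d\mu_n\leq\frac C{a_n}\sum_{\g\in S_n}\int_{O(\g)}(f+\eta_n)\,d\nu_o\leq C\int(f+\eta_n)\,d\nu_o. \]
Hence $\mu\leq C\nu_o$.
\end{proof}

\begin{prop}\label{unique}
The family $(\nu_x)$ is the same for all positive ground states, up to a constant factor, and $\nu_o$ is ergodic.
\end{prop}

\begin{proof}
Let $\Psi$ be a positive ground state, and let $A$ be an invariant set with $\nu_o(A)>0$. Then $1_A\Psi$ is a positive ground state, so $\mu(A)=1$ by Proposition~\ref{domination}. This cannot hold both for $A$ and for its complement. Hence $\nu_o$ is ergodic.

Let $\Psi'$ be another positive ground state, with measures $\nu'_x$. The ergodic quasi-invariant measures $\nu_o$ and $\nu'_o$ are not mutually singular, because both dominate $\mu$. So they are equivalent. We may therefore regard $\Psi$ and $\Psi'$ as maps to the same space $L^2(\nu_o)$, given by $(d\nu_x/d\nu_o)^{1/2}$ and $(d\nu'_x/d\nu_o)^{1/2}$.

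Choose a real number $t$ such that $\Phi:=\Psi'-t\Psi$ is orthogonal to $\Psi$ in $L^2_{\kappa_{\nu_o}}$, and suppose that $\Phi\neq0$. Then $\Phi$ is a ground state whose values are real functions. By Lemma~\ref{perron}, its pointwise modulus is a positive ground state with the same Gram kernel. This has two consequences. First, by the previous paragraph, $\Phi(x)\neq0$ almost everywhere for every $x$. Second, $\Phi(x)\Phi(y)\geq0$ almost everywhere for all $x,y$. So the sign of $\Phi(x)$ is a function on $\pp X$ that does not depend on $x$. It is invariant by equivariance, hence constant by ergodicity. This contradicts the orthogonality of $\Phi$ and $\Psi$. Thus $\Psi'=t\Psi$.
\end{proof}

\subsection{Proof of Theorem~\ref{ground} and Corollary~\ref{mohsen}}
Let $\Psi$ be a positive ground state with $\|\Psi\|^2=\Vol(M)$. By Lemma~\ref{perron} and Proposition~\ref{unique}, every ground state is congruent to a multiple of $\Psi$. This is the first assertion of Theorem~\ref{ground}. Corollary~\ref{mohsen} is Proposition~\ref{unique} for $V=\lambda_0$, because a minimizing family defines a positive ground state.

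We note that the representation on the closed span of $\Psi(X)$ is irreducible. Indeed, let $P$ be an orthogonal projection of this space that commutes with $\G$. Then $P\Psi$ is zero or a ground state. So $\la P\Psi(x),\Psi(y)\ra$ is a constant multiple of $K_\Psi(x,y)$, and $P$ is scalar.

\begin{prop}\label{approx}
Let $\pi_j$ be asymptotically tempered, and let $u_j\in H^1_{\pi_j}$ satisfy $\|u_j\|^2=\Vol(M)$ and $\limsup Q(u_j)\leq0$. Let $\Phi_j:=1_{(-\infty,1]}(L)u_j$. Then $u_j-\Phi_j\to0$ in $H^1$, the maps $\Phi_j$ are smooth, and $K_{\Phi_j}\to K_\Psi$ in $C^\infty_{loc}(X\times X)$.
\end{prop}

\begin{proof}
Set $r_j:=u_j-\Phi_j$. We have $Q(u_j)=Q(\Phi_j)+Q(r_j)$ and $Q(r_j)\geq\|r_j\|^2$, while $\liminf Q(\Phi_j)\geq0$ by Lemma~\ref{bottom}. So $Q(\Phi_j)$ and $Q(r_j)$ tend to $0$, and $r_j\to0$ in $H^1$. For every $k$, the sequence $L^k\Phi_j$ is bounded in $L^2$. Hence the kernels $K_{\Phi_j}$ are bounded in $C^\infty_{loc}$. By Lemma~\ref{compact}, any limit point is the kernel of a tempered map $\Phi$ with $\|\Phi\|^2=\Vol(M)$ and $Q(\Phi)\leq0$. Such a map is a ground state, so its kernel is $K_\Psi$.
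\end{proof}

The second assertion of Theorem~\ref{ground} follows, since the lowest eigenvalue $b(\pi_j)$ tends to $0$ by Lemma~\ref{bottom}. \qed

\section{Proof of Theorems~\ref{main} and~\ref{convergence}}\label{sec:proof}

\subsection{The minimizing map}
Let $E_0$ be the infimum of the energy over all tempered unit maps. It is finite: take $f\in C_c^\infty(X)$ positive on $\overline D$, and normalize the corresponding element of $H^1_{\reg}$. By Lemma~\ref{compact}, the infimum is attained. By Lemma~\ref{modulus}, it is attained by a unit map $u_0$ whose values are nonnegative functions in some $L^2(\pp X,\nu)$. This space has infinite dimension, since $\G$ is not amenable.

A variation of $u_0$ in a small ball extends equivariantly. So $u_0$ is locally energy minimizing, and it satisfies weakly
\begin{equation}\label{EL}
\D u_0=V_0\,u_0,\qquad V_0:=|du_0|^2\in L^1(M).
\end{equation}
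Positivity now plays the role of the hemisphere condition of \cite{HKW}.

\begin{prop}\label{smooth}
The map $u_0$ is smooth.
\end{prop}

\begin{proof}
Let $v:=\int_Du_0$, which is a nonzero nonnegative function on $\pp X$. The function $w:=\la u_0,v\ra$ on $X$ is bounded and nonnegative, and $\int_Dw=|v|^2>0$. By \eqref{EL}, $\D w=V_0w\geq0$. By the weak Harnack inequality, $w$ is locally bounded below by a positive constant.

Let $B$ be a small ball centered at $x$, and let $G_B$ be the Dirichlet Green function of $\D$ in $B$. For almost every $y\in B$,
\[ \int_BG_B(y,z)\,V_0(z)\,w(z)\,dz\leq w(y)\leq|v|. \]
By Fatou's lemma the left hand side is finite at $y=x$. If $m\geq3$, it follows that $d(x,\cdot)^{2-m}V_0$ is integrable near $x$. Therefore
\[ \lim_{r\to0}\ r^{2-m}\int_{B(x,r)}V_0=0. \]
If $m=2$, this limit holds because $V_0$ is integrable. By Proposition~\ref{epsreg}, $u_0$ is smooth near $x$.
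\end{proof}

From now on $L:=\D-V_0$, and $Q$ is its quadratic form.

\begin{lem}\label{stable}
We have $b(\reg)=0$, and $u_0$ is a ground state of $L$.
\end{lem}

\begin{proof}
Let $v\in H^1_{\reg}$ correspond to a function in $C_c^\infty(X)$. For real $t$, the unit map $u_t:=(u_0\oplus tv)/(1+t^2|v|^2)^{1/2}$ is tempered. Hence
\[ E_0\leq E(u_t)\leq\int_M\frac{V_0+t^2|dv|^2}{1+t^2|v|^2}=E_0+t^2Q(v)+O(t^4). \]
So $Q(v)\geq0$, and $b(\reg)\geq0$. On the other hand $Q(u_0)=0$, so $b(\reg)\leq b(\kappa_\nu)\leq0$ by Lemma~\ref{bottom}.
\end{proof}

Thus Sections~\ref{sec:potential} to~\ref{sec:ground} apply to $L$, with $\Psi=u_0$. Since $\int_MV_0=E_0$, every equivariant unit map $u$, tempered or not, satisfies
\begin{equation}\label{key}
E(u)-E_0=Q(u).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{main}]
By \eqref{key}, a tempered unit map has energy $E_0$ if and only if it is a ground state of $L$. By Theorem~\ref{ground}, this happens if and only if it is congruent to $u_0$. Replace $\nu$ by $\nu_o$. Then $\nu$ is ergodic and each $u_0(x)$ is positive almost everywhere, by Propositions~\ref{domination} and~\ref{unique}. Irreducibility was shown in Section~\ref{sec:ground}. By Proposition~\ref{hardy}, $L$ has no ground state in $\reg$. Finally, the equality $E(\reg)=E_0$ is Theorem~\ref{convergence}, proved below, for the constant sequence $\pi_j=\reg$.
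\end{proof}

\begin{remark}\label{symmetric}
The same argument identifies $u_0$. Suppose that $u$ is a unit map which is a ground state of some operator $\D-V$ with $b(\reg)=0$. Then $V=|du|^2$, and \eqref{key} holds with $E(u)$ and $V$ in place of $E_0$ and $V_0$. So $u$ is congruent to $u_0$. On a rank one symmetric space, this applies to the square root of the Poisson kernel, with $V=h^2/4$.

In general, $u_0$ need not be an immersion. If $M$ and $X$ are replaced by their products with a closed manifold, the criterion shows that $u_0$ is constant along the new factor.
\end{remark}

\subsection{Strongly convergent representations}

\begin{proof}[Proof of Theorem~\ref{convergence}]
By Lemma~\ref{bottom}, $b(\pi_j)\to0$. By \eqref{key},
\[ E(\pi_j)\geq E_0+b(\pi_j)\Vol(M). \]
Choose $v_j\in H^1_{\pi_j}$ with $\|v_j\|^2=\Vol(M)$ and $Q(v_j)\to0$. Proposition~\ref{approx} gives smooth maps $\Phi_j\in H^1_{\pi_j}$ such that
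\begin{equation}\label{model}
K_{\Phi_j}\to K_{u_0}\quad\text{in }C^\infty_{loc}(X\times X).
\end{equation}
In particular $|\Phi_j|\to1$ and $|d\Phi_j|^2\to V_0$ uniformly. So the unit maps $\Phi_j/|\Phi_j|$ are defined for $j$ large, and their energies are at most $E_0+o(1)$. This shows that $E(\pi_j)\to E_0$.

If $u_j$ are unit maps with $E(u_j)\to E_0$, then $Q(u_j)\to0$ by \eqref{key}. By Proposition~\ref{approx}, $u_j$ differs by $o(1)$ in $H^1$ from smooth maps that satisfy \eqref{model}. This proves 1).

Assume now that the $u_j$ are minimizers. For $j$ large, the image of $\pi_j$ is not abelian, so the real dimension of $H_j$ is at least $4$. Let $\e_0$ and $r_0$ be as in Proposition~\ref{epsreg}. As $V_0$ is bounded, we can fix $r\leq r_0$ such that $r^{2-m}\int_{B(x,r)}V_0\leq\e_0/2$ for all $x$. By 1), $|du_j|^2\to V_0$ in $L^1(M)$. Hence, for $j$ large, $u_j$ satisfies the hypothesis of Proposition~\ref{epsreg} in every ball of radius $r$. So $u_j$ is smooth, and all its derivatives are bounded uniformly in $j$. The kernels $K_{u_j}$ are then bounded in $C^\infty_{loc}$, and 2) follows from 1).
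\end{proof}

\begin{proof}[Proof of Corollary~\ref{maximizers}]
Testing $\D-W\geq0$ on unit maps gives $\Lambda(\pi_j)\leq E(\pi_j)$. Since $\G$ is not amenable, the bottom of the spectrum of $\D$ on $L^2(X)$ is positive \cite{Br}. For $0<t<1$ we have $\D-(1-t)V_0=(1-t)L+t\D$. By Lemma~\ref{bottom}, applied to $L$ and to $\D$, the function $(1-t)V_0$ is admissible for $\pi_j$ when $j$ is large. Hence $\Lambda(\pi_j)\to E_0$.

Let $\beta$ be a weak limit point of the measures $W_j\,d\Vol$. It has mass $E_0$. Let $f$ be a smooth real function on $M$, and test $\D-W_j\geq0$ on $f\Phi_j$, with $\Phi_j$ as in \eqref{model}. In the limit,
\[ \int_Mf^2\,d\beta\leq\int_M|df|^2+V_0f^2. \]
Equality holds for $f=1$. Taking $f=1+t\varphi$ and differentiating at $t=0$, we get $\beta=V_0\,d\Vol$.
\end{proof}

\section{Appendix: Uniform regularity}\label{sec:appendix}

For a fixed target, the next statement is the theorem of Schoen and Uhlenbeck \cite{SU}. Versions for spheres of large or infinite dimension appear in \cite{KS} and \cite{Vi}. We prove the form that we need, using the projection device of \cite{HKL}.

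\begin{prop}\label{epsreg}
There are $\e_0,r_0>0$, depending only on $(M,g)$, with the following property. Let $H$ be a separable real Hilbert space of dimension at least $3$, and let $r\leq r_0$. Let $u\in H^1(B(x,r);H)$ minimize the energy among unit maps with the same boundary values, and assume that
\[ r^{2-m}\int_{B(x,r)}|du|^2\leq\e_0. \]
Then $u$ is smooth on $B(x,r/8)$, where its $C^k$ norm is bounded in terms of $k$, $r$ and $(M,g)$ only.
\end{prop}

\begin{proof}
Let $\eta\in(0,1/2)$ be a small constant, chosen below. If $r_0$ is small, then in normal coordinates $u$ minimizes the Euclidean energy on every ball up to a factor $1+\eta$. Rescale such a ball to $B_1$, and let $\mathcal E:=\int_{B_1}|\nabla u|^2$. In Steps 1 and 2 the constants depend only on $m$.

\smallskip
{\it Step 1. Comparison with a harmonic map to $H$.}
Choose $\rho\in(1/2,1)$ such that the trace of $u$ on $\pp B_\rho$ is in $H^1$, with energy at most $C\mathcal E$. Let $h:B_\rho\to H$ be its harmonic extension. Then $|h|\leq1$ and $\int|\nabla h|^2\leq\mathcal E$, and $\int|u-h|^2\leq C\mathcal E$ by the Poincar\'e inequality.

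For scalar functions, harmonic extension maps $H^1(\pp B_\rho)$ to $H^{3/2}(B_\rho)\subset W^{1,p}(B_\rho)$, where $p=2m/(m-1)$. Applying this to each coordinate and using Minkowski's inequality, we get $\|\nabla h\|_{L^p}^2\leq C\mathcal E$. The set $Z:=\{|h|<1-\eta\}$ has measure at most $C\eta^{-2}\mathcal E$. By H\"older's inequality,
\[ \int_Z|\nabla h|^2\leq C(\eta^{-2}\mathcal E)^{1/m}\mathcal E. \]

Let $\zeta$ be a smooth function with values in $[0,1]$, equal to $1$ on $[0,3/8]$ and to $0$ on $[1/2,\infty)$. For $v$ in the ball of radius $1/4$ of a fixed three dimensional subspace of $H$, set
\[ \Pi_v(z):=\frac{z-\zeta(|z|)v}{|z-\zeta(|z|)v|}. \]
Then $\Pi_v(z)=z/|z|$ for $|z|\geq1/2$, and $\|D\Pi_v(z)\|\leq C/|z-v|$ for $|z|\leq1$. The average of $|z-v|^{-2}$ over $v$ is bounded independently of $z$. So we can choose $v$ such that $h\neq v$ almost everywhere and
\[ \int_Z|\nabla h|^2|h-v|^{-2}\leq C\int_Z|\nabla h|^2. \]
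By truncating the denominator of $\Pi_v$, one sees that $\Pi_v\circ h$ is in $H^1$. It is a unit map with the same boundary values as $u$, and $|\nabla(\Pi_v\circ h)|\leq(1-\eta)^{-1}|\nabla h|$ outside $Z$. By minimality,
\[ \int_{B_\rho}|\nabla(u-h)|^2=\int_{B_\rho}|\nabla u|^2-\int_{B_\rho}|\nabla h|^2\leq C\big(\eta+(\eta^{-2}\mathcal E)^{1/m}\big)\mathcal E. \]

\smallskip
{\it Step 2. Decay of the energy.}
The function $|\nabla h|^2$ is subharmonic. Hence, for $\vartheta\leq1/4$,
\[ \vartheta^{2-m}\int_{B_\vartheta}|\nabla u|^2\leq C\Big(\vartheta^2+\vartheta^{2-m}\big(\eta+(\eta^{-2}\mathcal E)^{1/m}\big)\Big)\mathcal E. \]
Choose $\vartheta$, then $\eta$, then $\e_1$, so that the right hand side is at most $\vartheta^{3/2}\mathcal E$ whenever $\mathcal E\leq\e_1$. If $\e_0$ is small enough, this estimate can be iterated around every point $y\in B(x,r/2)$. It gives
\begin{equation}\label{morrey}
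\int_{B(y,t)}|du|^2\leq C(r)\,t^{m-1/2}\qquad\text{for }t\leq r/4.
\end{equation}

\smallskip
{\it Step 3. Higher derivatives.}
We have $\D u=|du|^2u$. For a unit vector $e\in H$, the function $f:=\la u,e\ra$ satisfies $|f|\leq1$ and $|\D f|\leq|du|^2$. For $y\in B(x,r/4)$, the Green representation formula and \eqref{morrey} give
\[ |\nabla f(y)|\leq C(r)+C\int_{B(x,r/2)}d(y,z)^{1-m}|du(z)|^2\,dz\leq C(r). \]
As this bound is uniform in $e$, the map $u$ is Lipschitz. So $\D f$ is bounded, and $f$ is bounded in $C^{1,1/2}$ on smaller balls, uniformly in $e$. Hence $u$ is bounded in $C^{1,1/2}$, and $|du|^2u$ in $C^{0,1/2}$. The Schauder estimates, applied in the same way to the functions $\la u,e\ra$, bound all higher derivatives by induction.
\end{proof}

\end{document}
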